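\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ech}{\mathsf{e}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\yg}{y^{\mathrm g}}
\newcommand{\yd}{y^{\mathrm d}}
\newcommand{\Wr}{\operatorname{Wr}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

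\title{Instability of particle-like solutions\\
in the Einstein--Dirac--Maxwell system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every spherically symmetric particle-like solution of the
Einstein--Dirac system (Dirac star) with frequency $\omega\in(0,m)$ is
linearly and nonlinearly unstable, already under spherically symmetric
perturbations. The linearization has infinitely many growing modes, whose
frequencies accumulate at $m+\omega$. The same holds for the
Dirac--Maxwell system in the singlet state, and for the
Einstein--Dirac--Maxwell system when the ADM mass is nonnegative and the
charge-to-mass ratio is not critical. There is no assumption on the
amplitude or the number of nodes, and no spectral or genericity
hypothesis. In particular, the weakly coupled ground states of Finster,
Smoller and Yau, which have been regarded as stable, are unstable,
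although their nonrelativistic limit is the stable ground state of the
Choquard equation. The cause is a resonance between bound states of
negative energy and free waves of positive energy. We show that the
coupling between them cannot vanish, by continuing it analytically to zero
frequency, where it has an explicit logarithmic singularity.
\end{abstract}

\section{Introduction and results}
\label{sect-intro}

A classical model of a particle of spin $1/2$ should be a localized
solution of the Dirac equation which is held together by its own fields,
and which is stable. Localized solutions are known to exist. For the
Dirac--Maxwell system they were computed in \cite{Wak66} and constructed
variationally in \cite{EGS96,Abe98}. Finster, Smoller and Yau
\cite{FSY99a,FSY99b} included gravity and found numerically families of
regular solutions of positive mass, now often called Dirac stars; see
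\cite{HA26} for recent computations. Their existence near the
nonrelativistic limit was proved by Stuart \cite{Stu10} and Rota Nodari
\cite{RN10a,RN10b}, who perturbed the ground state of the Choquard
equation. Comech and Stuart \cite{CS18} did the same for the
Dirac--Maxwell system. This paper is concerned with stability.

We work in the setting of \cite{FSY99a,FSY99b}, with two Dirac fields of
mass $m>0$ and charge $\ech\in\R$ in a singlet state. The units are
Gaussian, Planck's constant and the speed of light equal one, and $G\ge0$
is Newton's constant. The metric is
\[
\frac{S^2}{a^2}\,dt^2-a^2dr^2-r^2d\Omega^2,
\qquad
a=\Big(1-\frac{2G\mu}{r}\Big)^{-1/2},
\]
and we write $c=S/a^2$. The electromagnetic potential has only a time
component, and $V=\ech A_0$. The two spinors are $a^{-1/2}\Psi_1$ and
$a^{-1/2}\Psi_2$, where
\begin{equation}\label{ansatz}
\Psi_j=\frac{1}{\sqrt{8\pi}\,r}
\begin{bmatrix}\psi_1\bm e_j\\-i\psi_2\sigma^r\bm e_j\end{bmatrix}
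\quad(\kappa=-1)
\qquad\text{or}\qquad
\Psi_j=\frac{1}{\sqrt{8\pi}\,r}
\begin{bmatrix}i\psi_1\sigma^r\bm e_j\\\psi_2\bm e_j\end{bmatrix}
\quad(\kappa=1).
\end{equation}
Here $\bm e_1,\bm e_2$ is the standard basis of $\C^2$,
$\bm\sigma=(\sigma_1,\sigma_2,\sigma_3)$ are the Pauli matrices,
$\sigma^r=\bm\sigma\cdot x/r$, and $\kappa$ labels the parity. The unknown
is $\psi=(\psi_1,\psi_2)$, a $\C^2$-valued function of $(t,r)$. With a
prime denoting $\partial_r$, put
\[
J=\begin{bmatrix}0&-1\\1&0\end{bmatrix},\qquad
B=m\sigma_3+\frac{\kappa}{r}\sigma_1,\qquad
K=\Re\psi^*J\psi',\qquad P=\psi^*B\psi .
\]
The Einstein--Dirac--Maxwell system consists of the Dirac equation
\begin{equation}\label{dirac}
i\partial_t\psi=\cD\psi:=J\Big(c\psi'+\frac{c'}2\psi\Big)+caB\psi+V\psi
\end{equation}
and the constraints
\begin{equation}\label{constraints}
q'=|\psi|^2,\qquad
\mu'=\frac K{a^2}+\frac Pa+\frac{\ech^2q^2}{2r^2},\qquad
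\frac{S'}S=\frac Gr(2K+aP),\qquad
V'=-\frac{\ech^2Sq}{r^2},
\end{equation}
with $q=\mu=0$ at $r=0$ and $S=1$, $V=0$ at $r=\infty$. See
\cite[\S8]{FSY99a} and \cite[\S II]{DPK19} for the time-dependent
equations, and \cite{FSY99b} for the electromagnetic terms. The other
Maxwell and Einstein equations follow from conservation of charge, the
Bianchi identities and regularity at the centre. The quantities
$Q=q(\infty)$ and $M=\mu(\infty)$ are the particle number and the ADM
mass. The case $\ech=0$ is the Einstein--Dirac system. The case $G=0$ is
the Dirac--Maxwell system for a singlet, whose stationary equations are the
electrostatic equations of \cite{Wak66}.

Let $\cH^s$ be the space of those $\psi$ for which $\Psi=(\Psi_1,\Psi_2)$
belongs to $H^s(\R^3;\C^8)$, and denote its norm by $\|\cdot\|_s$. Thus
$\cH^0=L^2((0,\infty),dr;\C^2)$. By a \emph{solitary wave} we mean a
solution
\[
\psi(t,r)=\phi(r)e^{-i\omega t},\qquad\phi(r)\in\R^2,\qquad\phi\not\equiv0,
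\]
for which $\Psi$, $a>0$, $S>0$ and $V$ are smooth on $\R^3$ and $Q$, $M$
are finite. We regard $q,\mu,S,V$ as functionals of $\psi$, substitute
$\psi=(\phi+\xi)e^{-i\omega t}$ in \eqref{dirac}, and keep the terms linear
in $(\xi_+,\xi_-)=(\xi,\bar\xi)$. This gives
\[
i\partial_t\begin{bmatrix}\xi_+\\\xi_-\end{bmatrix}
=\cL\begin{bmatrix}\xi_+\\\xi_-\end{bmatrix},
\]
where $\cL$ is an operator in $\cH^0\oplus\cH^0$, written out in
\eqref{def-L}. An eigenvalue $\lambda$ of $\cL$ with $\Im\lambda>0$ gives
an exponentially growing perturbation.

On the basis of a numerical study of the linearized equations and a Conley
index argument, it was concluded in \cite{FSY99a,FSY99b} that the solitary
waves are linearly stable under spherically symmetric perturbations when
the coupling is weak, and that they lose stability at a turning point of
the branch. The simulations in \cite{DPK19} support this picture. So does
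the expectation, formulated in \cite{CS18}, that waves of small amplitude
inherit their stability properties from the nonrelativistic limit, since
the Choquard ground state is orbitally stable \cite{CL82}. That expectation
has been confirmed for a range of power nonlinearities in the Soler model
\cite{CGG14,BC19}; see also \cite{CZ13} for a Dirac--Coulomb model. We know
of no earlier theorem which decides the stability of a solitary wave of the
Einstein--Dirac system. Our result is that the stable branch does not
exist.

\begin{theorem}\label{thm-main}
Let $\phi e^{-i\omega t}$ be a solitary wave of
\eqref{dirac}--\eqref{constraints} with $0<\omega<m$, and assume that
\begin{equation}\label{hyp}
Gm^2\ne\ech^2,\qquad GmM+\ech^2Q>0 .
\end{equation}
\begin{enumerate}
\item
For all large integers $j$, the operator $\cL$ has an eigenvalue
$\lambda_j$ such that
\begin{equation}\label{rydberg}
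\Im\lambda_j>0,\qquad
\lambda_j=m+\omega-\frac{m\,(GmM+\ech^2Q)^2}{2j^2}+o(j^{-2})
\quad\text{as }j\to\infty .
\end{equation}
The corresponding eigenfunction is smooth and decays exponentially.
\item
The solitary wave is orbitally unstable. More precisely, for every integer
$s\ge4$ there is $d_0>0$ with the following property. For every $\eta>0$
there are $T>0$ and a solution $\psi\in C([0,T];\cH^s)$ of
\eqref{dirac}--\eqref{constraints} such that
\[
\|\psi(0)\|_0^2=Q,\qquad\|\psi(0)-\phi\|_s<\eta,\qquad
\inf_{\theta\in\R}\|\psi(T)-e^{i\theta}\phi\|_0\ge d_0 .
\]
\end{enumerate}
\end{theorem}

For a solitary wave, \eqref{dirac} and \eqref{constraints} give
$\mu'=(\omega-V)|\phi|^2/S+\ech^2q^2/(2r^2)$. Hence $M>0$ whenever
$V<\omega$ everywhere, and in particular when $\ech=0$. This gives:

\begin{corollary}\label{cor-main}
The conclusions of Theorem~\ref{thm-main} hold for every solitary wave with
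$0<\omega<m$ of the Einstein--Dirac system $(G>0,\ \ech=0)$ and of the
singlet Dirac--Maxwell system $(G=0,\ \ech\ne0)$. For the
Einstein--Dirac--Maxwell system with $\ech^2\ne Gm^2$, they hold for every
solitary wave with $0<\omega<m$ and $M\ge0$.
\end{corollary}

\begin{remark}
The corollary applies to the solutions of \cite{Stu10,RN10a,RN10b},
however close they are to the Choquard ground state. Stability is therefore
not inherited from the nonrelativistic limit. We expect the growth rates to
be extremely small in that regime (see \S\ref{sect-heur}), which would
explain why they were not seen in \cite{FSY99a,DPK19}. We do not estimate
them here.
\end{remark}

\begin{remark}
The theorem does not cover the critical coupling $\ech^2=Gm^2$, or
frequencies $\omega\le0$. In particular it does not apply to the waves
constructed in \cite{CS18}, which have $\omega$ near $-m$ and are not
spherically symmetric. It is a statement about the classical equations,
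where nothing prevents the states of negative energy from being populated.
\end{remark}

The underlying mechanism is well known. An embedded eigenvalue of negative
Krein signature becomes unstable if it is coupled to the continuous
spectrum \cite{Gri90,CPV05}. Related phenomena occur for relativistic stars
with ergoregions \cite{Fri78} and for nonlinear Dirac equations
\cite{BPZ98,BC16}. Rigorous results of this type usually rely on a small
parameter and on the assumption that a Fermi golden rule coefficient is not
zero. Our main task is to do without both. The proof that the coupling does
not vanish draws on a principle of potential scattering: the singularities
of analytically continued scattering data are determined by the tail of the
potential \cite{dAR65}. The analysis at the threshold is a version of
quantum defect theory \cite{Sea83} with a complex boundary condition. The
passage from linear to nonlinear instability follows Grenier \cite{Gre00}.

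The paper is organized as follows. In \S\ref{sect-heur} we explain the
mechanism informally. In \S\ref{sect-ext} we study the Dirac equation far
from the centre, and in \S\ref{sect-lin} we reduce the eigenvalue problem
to four ordinary differential equations. The two parts of
Theorem~\ref{thm-main} are proved in \S\ref{sect-proof} and
\S\ref{sect-nonlin}. Throughout, $u\cdot v=u^Tv$ is the bilinear product,
and
\[
k(E)=\sqrt{m^2-E^2},\qquad\epsilon=k(\omega),\qquad\lambda_0=m+\omega .
\]
The number $\epsilon\in(0,m)$ is not assumed to be small.

\section{Heuristics on the instability}
\label{sect-heur}

This section is not used in the proofs. In a mode of frequency $\lambda$,
the components $\xi_+$ and $\xi_-$ behave at large distances like Dirac
waves of energies $\omega+\lambda$ and $\omega-\lambda$. Take $\lambda$
slightly below $\lambda_0$, so that $\omega-\lambda$ is slightly above
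$-m$. A wave of this energy is attracted to the centre by gravity. It is
also attracted by the electric field; this is the form of the Klein paradox
which is used in \cite{CS18}. The total potential is $-(GmM+\ech^2Q)/r$,
and it has an infinite series of bound states, which accounts for
\eqref{rydberg}. The other energy $\omega+\lambda$ is close to $m+2\omega$.
Since $\omega>0$, it lies in the continuous spectrum.

The linearized flow preserves $\|\xi_+\|_0^2-\|\xi_-\|_0^2$. So if a bound
state in the component $\xi_-$ emits waves in the component $\xi_+$, its
own amplitude must increase. In the language of particles, two particles of
energy $\omega$ collide, one falls into a bound state of energy close to
$-m$, and the other escapes.

The question is whether any waves are emitted. For small $\epsilon$, the
source varies on the length scale $1/\epsilon$, while the emitted
wavelength is of order $1/m$. One expects the amplitude to be smaller than
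every power of $\epsilon$, and thus invisible to a nonrelativistic
expansion. For waves of large amplitude there is no expansion at all.

We use instead the fact that the bound states accumulate. If none of them
radiates, then by analyticity there is a nonradiating solution for every
$\lambda$ near $\lambda_0$, provided that $\xi_-$ is allowed to grow at
infinity. This property can be continued along the real axis down to
$\lambda=0$. For small $\lambda$, the emission amplitude contains the
integral of a product of two growing waves and two factors of $\phi$. The
integrand decays at the rate
\[
2k(\omega)-k(\omega+\lambda)-k(\omega-\lambda)\approx m^2\lambda^2/\epsilon^3 .
\]
The integral therefore has a singularity at $\lambda=0$ which comes from
very large $r$, where only the Newton and Coulomb forces matter. This
singularity is a nonzero multiple of $(Gm^2-\ech^2)\log\lambda$, and no
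other term can cancel it.

\section{The exterior region: Dirac waves in the Reissner--Nordstr\"om field}
\label{sect-ext}

From now on we fix a solitary wave as in Theorem~\ref{thm-main}. Unless
stated otherwise, $a,c,S,V,q,\mu,\cD$ refer to this wave. Put
\[
n=\frac1c=\frac{a^2}S,\qquad w=\omega-V,\qquad f=\sqrt c\,\phi,\qquad
H(r,E)=n(E-V)-aB .
\]
The stationary equations are
\begin{equation}\label{static}
\begin{gathered}
Jf'=H(r,\omega)f,\qquad q'=nf\cdot f,\qquad w'=\frac{\ech^2Sq}{r^2},\\
\mu'=\frac{nw}Sf\cdot f+\frac{\ech^2q^2}{2r^2},\qquad
\frac{S'}S=\frac{Gn}r\,f\cdot(2nw-aB)f .
\end{gathered}
\end{equation}
The deviation from the Reissner--Nordstr\"om field is measured by
\[
\Upsilon=\Big(q-Q,\ \ \mu-M+\frac{\ech^2Q^2}{2r},\ \ S-1,\ \
V-\frac{\ech^2Q}r\Big).
\]

\begin{lemma}\label{lemma-tail}
Let $0<b<\epsilon$ and $0<\theta<\pi/2$. If $R$ is large, then $f$ and
$\Upsilon$ extend holomorphically to the sector
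$\Sigma_{R,\theta}=\{r\in\C:|\arg(r-R)|<\theta\}$, where they satisfy
$f=O(e^{-b\Re r})$ and $\Upsilon=O(e^{-2b\Re r})$.
\end{lemma}

\begin{proof}
The matrix $-JH(r,\omega)$ tends to $-J(\omega-m\sigma_3)$, whose
eigenvalues are $\pm\epsilon$. Since $f\in L^2$, it follows that
$f=O(e^{-br})$ on the real axis. By \eqref{static},
\begin{equation}\label{ups}
\Upsilon'=O(|r|^{-2}|\Upsilon|)+O(|f|^2).
\end{equation}
As $\Upsilon(\infty)=0$, Gronwall's inequality gives
$\Upsilon=O(e^{-2br})$ on the real axis.

The vector $U=(f,\Upsilon)$ satisfies an equation $U'=A_0U+N(r,U)$, where
$A_0=\diag(-J(\omega-m\sigma_3),0)$. The function $N$ is holomorphic for
$|r|$ large and $|U|$ small, $N(r,0)=0$, and
$|\partial_UN|\le C(|r|^{-1}+|U|)$. Let $\Pi$ be the spectral projection of
$A_0$ for the eigenvalue $-\epsilon$. For real $r\ge R$,
\[
U(r)=e^{-\epsilon(r-R)}\Pi U(R)
+\int_R^re^{-\epsilon(r-t)}\Pi N(t,U(t))\,dt
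-\int_r^{r+\infty}e^{A_0(r-t)}(1-\Pi)N(t,U(t))\,dt .
\]
Keep $\Pi U(R)$ fixed, and read this as an equation for holomorphic
functions on $\Sigma_{R,\theta}$, with straight paths of integration and
the norm $\sup e^{b\Re(r-R)}|U(r)|$. The two integral operators are bounded
independently of $R$. For large $R$, the right-hand side is thus a
contraction of a small fixed ball. The same is true on the half-line
$[R,\infty)$, where the given solution has norm $O(e^{-bR})$. By
uniqueness, the holomorphic fixed point extends the given solution. The
bound for $\Upsilon$ follows by applying \eqref{ups} along horizontal
lines.
\end{proof}

In particular $\phi\in\cH^s$ for all $s$. Moreover
$H-H_\ext=O(e^{-2b\Re r})$, locally uniformly in $E$, where
\[
H_\ext(r,E)=a_\ext^2\Big(E-\frac{\ech^2Q}r\Big)-a_\ext B,\qquad
a_\ext=\Big(1-\frac{2GM}r+\frac{G\ech^2Q^2}{r^2}\Big)^{-1/2}.
\]
We now study, for large $r$, the \emph{exterior equation}
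\begin{equation}\label{exterior}
Jy'=H_\ext(r,E)\,y .
\end{equation}
For $E\ne m$ the first row expresses $y_1$ through $y_2$ and $y_2'$. The
function $Y=y_2\big((H_\ext)_{11}/(E-m)\big)^{-1/2}$ then satisfies
\begin{equation}\label{scalar}
Y''=\Big(k^2-\frac{2Z(E)}r+O(r^{-2})\Big)Y,\qquad
Z(E)=GM(2E^2-m^2)-\ech^2QE ,
\end{equation}
with $k^2=m^2-E^2$. The first two terms come from
$-(H_\ext)_{11}(H_\ext)_{22}$. The remainder is holomorphic in $E$, and in
$r$ in a full neighbourhood of infinity. By \eqref{hyp},
\[
Z(-m)=m\,(GmM+\ech^2Q)>0 .
\]

We recall the basic fact about irregular singular points of rank one
\cite[Ch.~7, \S2]{Olv74}. For $k\ne0$ and a chosen value of $\arg k$,
equation \eqref{scalar} has a unique solution such that
\begin{equation}\label{jost}
Y=e^{-kr}r^{Z/k}\big(1+O(1/r)\big)
\end{equation}
in closed subsectors of $|\arg(kr)|<3\pi/2$. This relation may be
differentiated in $r$. The solution is given by a convergent Volterra
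iteration, so it is holomorphic in the parameters, and the error is locally
uniform in them.

For $E$ near $\omega$, write $E=m\cos2\vartheta$, $k=m\sin2\vartheta$ and
$\nu(E)=Z(E)/k(E)$. Applying \eqref{jost} to $k$ and to $e^{i\pi}k$, we
obtain a decaying and a growing solution of \eqref{exterior}, holomorphic
in $E$:
\begin{equation}\label{yd-yg}
\yd=e^{-kr}r^{\nu}\left(\begin{bmatrix}\cos\vartheta\\-\sin\vartheta
\end{bmatrix}+O(1/r)\right),\qquad
\yg=e^{kr}r^{-\nu}\left(\begin{bmatrix}\cos\vartheta\\\sin\vartheta
\end{bmatrix}+O(1/r)\right).
\end{equation}
Their Wronskian is $\yd\cdot J\yg=-k/m$. Since $H-H_\ext=O(e^{-2br})$ for
all $b<\epsilon$, Volterra iteration from infinity gives a solution
$\yd(r,\omega)+O(e^{-2\epsilon r})$ of $Jy'=H(r,\omega)y$. It spans the
space of decaying solutions, and so
\begin{equation}\label{f-asym}
f(r)=C_f\,\yd(r,\omega)+O(e^{-2\epsilon r}),\qquad C_f\ne0 .
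\end{equation}

Next, continue $k(E)$ through the upper half-plane to a neighbourhood of
$E=m+2\omega$. Then \eqref{jost} gives the \emph{outgoing solution}
$y^{\rm out}(r,E)$, which is asymptotic to $e^{-kr}r^{\nu}(m+E,-k)^T$. It
decays exponentially when $\Im E>0$. For real $E$ we have
$k=-i\sqrt{E^2-m^2}$, and therefore
\begin{equation}\label{out-flux}
\Im\big((y^{\rm out})^*Jy^{\rm out}\big)=-2(m+E)\sqrt{E^2-m^2}<0 .
\end{equation}

The last result of this section says that every holomorphic boundary
condition, self-adjoint or not, produces a series of bound states at the
threshold $E=-m$.

\begin{lemma}\label{lemma-threshold}
Let $y(r,E)$ be a solution of \eqref{exterior} which is holomorphic in $E$
near $-m$, with $y(\cdot,-m)\not\equiv0$. Then $y(\cdot,-m)$ is not square
integrable at infinity. Moreover, for all large integers $j$ there is
\[
E_j=-m+\frac{Z(-m)^2}{2mj^2}+o(j^{-2})\in\C
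\]
such that $y(\cdot,E_j)$ decays exponentially.
\end{lemma}

The proof uses two classical theorems; see \cite{LR16}. The
\emph{Ramis--Sibuya theorem} concerns bounded holomorphic functions on
finitely many open sectors which cover a punctured disc about $z=0$. If
their differences on the overlaps are $O(e^{-C/|z|})$ with $C>0$, then they
have a common asymptotic power series of Gevrey order one. \emph{Watson's
theorem} says that a holomorphic function on a sector of opening greater
than $\pi$ vanishes identically if it is asymptotic, in the Gevrey sense of
order one, to the zero series.

\begin{proof}
Put $x=Z(E)r$, $z=k/Z(E)$ and $\nu=1/z$. Then $z^2$ is a local coordinate
at $E=-m$. The given family becomes a solution $Y(x,z^2)$, holomorphic in
$z^2$ and nontrivial at $z=0$, of
\begin{equation}\label{scaled}
Y_{xx}=\Big(z^2-\frac2x+O(x^{-2})\Big)Y .
\end{equation}
We continue solutions to the logarithmic cover of $\{|x|>x_0\}$, and write
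$\Wr(F,Y)=FY_x-F_xY$. For $z=0$, the equation has a singular point of rank
one in the variable $\sqrt x$. It has the independent solutions
\[
F_0^\pm\sim e^{\mp i\pi/4}(x/2)^{1/4}e^{\mp i\sqrt{8x}} .
\]
These asymptotics hold for $x>0$ and in the sector $0<\mp\arg x<2\pi$,
where $F_0^\pm$ is recessive. No nontrivial combination of $F_0^\pm$ is
square integrable on the positive axis. This proves the first assertion.

For $z\ne0$, we use \eqref{jost} to define solutions $F^\pm(x,z)$ by
\begin{equation}\label{def-F}
F^\pm(x,z)\sim z^{-1/2}e^{-zx}\big(2e^{1\mp i\pi}z^2x\big)^{1/z},
\qquad x\to\infty,\quad|\arg(zx)|<3\pi/2 .
\end{equation}
Here and below, the argument of a product is the sum of the arguments.

\smallskip
\emph{Step 1: $F^\pm(\cdot,z)\to F_0^\pm$ locally uniformly as $z\to0$ with
$\pi/4\le\pm\arg z\le7\pi/4$.}
The two signs are symmetric, and we take the upper one. Let
$\gamma=\arg z$ and $x=e^{-i\gamma}t$ with $t>0$. Then \eqref{scaled} reads
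\[
Y_{tt}=\big(\cP+O(t^{-2})\big)Y,\qquad\cP=|z|^2+2e^{i(\pi-\gamma)}/t .
\]
We have $|\arg\cP|\le3\pi/4$ and $|\cP|\ge C^{-1}(|z|^2+1/t)$. Hence
$\Re\sqrt\cP>0$, and
\[
|\cP^{-1/4}(\cP^{-1/4})_{tt}|+|\cP|^{-1/2}t^{-2}\le Ct^{-3/2},
\]
uniformly down to $|z|=0$. By the Liouville--Green theorem
\cite[Ch.~6, Theorem~11.1]{Olv74}, there is a recessive solution
\begin{equation}\label{LG}
e^{-i\gamma/2}\cP^{-1/4}e^{-\Theta}\big(1+O(t^{-1/2})\big),\qquad
\Theta=\int_0^t\sqrt\cP\,dt .
\end{equation}
The last factor solves a Volterra equation whose kernel is dominated by
$Ct^{-3/2}$. So this solution and its derivative depend continuously on
$(|z|,\gamma)$, including at $|z|=0$. At $|z|=0$ the solution is $F_0^+$,
for every $\gamma$. For $z\ne0$, integration gives
\[
\Theta=t\sqrt\cP-\nu\log\big(1-z^2x-zt\sqrt\cP\big)
=zx-\nu-\nu\log(2e^{-i\pi}z^2x)+o(1)\qquad(t\to\infty).
\]
The logarithm is the principal one, since each of the three terms under it
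has its argument between $0$ and $\gamma-\pi$. Comparing with
\eqref{def-F}, we see that \eqref{LG} is $F^+(x,z)$. This proves the claim.

\smallskip
\emph{Step 2: there are $C_\pm\ne0$ and integers $N_\pm\ge0$ such that}
\begin{equation}\label{finite-order}
\Wr\big(F^\pm(\cdot,e^{\pm i\pi}z),Y(\cdot,z^2)\big)
=z^{N_\pm}\big(C_\pm+o(1)\big),\qquad z\to0,\quad|\arg z|\le\pi/4 .
\end{equation}
Again we take the upper sign. Choose a second family of solutions
$Y_1(x,z^2)$, holomorphic in $z^2$, with $\Wr(Y,Y_1)=1$ and
$\Wr(F_0^+,Y_1(\cdot,0))\ne0$. The last condition can be met by adding $Y$
to $Y_1$ if necessary. By Step~1, the function
\[
\mathfrak m(z)=\frac{\Wr(F^+(\cdot,z),Y)}{\Wr(F^+(\cdot,z),Y_1)}
\]
is bounded and holomorphic for small $z$ with $\pi/4<\arg z<7\pi/4$, and
its denominator has a nonzero limit at $z=0$. From \eqref{def-F} we find
$\Wr(F^+(\cdot,z),F^+(\cdot,e^{i\pi}z))=-2ie^{-2\pi i/z}$. Since $Y$ and
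$Y_1$ depend only on $z^2$, for $\pi/4<\arg z<3\pi/4$ we get
\[
\mathfrak m(z)-\mathfrak m(e^{i\pi}z)
=\frac{-2i\,e^{-2\pi i/z}}
{\Wr(F^+(\cdot,z),Y_1)\,\Wr(F^+(\cdot,e^{i\pi}z),Y_1)} .
\]
This difference is nonzero and is $O(e^{-\sqrt2\pi/|z|})$. The
Ramis--Sibuya theorem, applied to $\mathfrak m(z)$ and
$\mathfrak m(e^{i\pi}z)$, shows that $\mathfrak m$ has an asymptotic series
of Gevrey order one. The sector has opening $3\pi/2$ and
$\mathfrak m\not\equiv0$, so by Watson's theorem the series is not zero.
Its first nonzero term gives \eqref{finite-order}.

\smallskip
\emph{Step 3.} Let $|\arg z|\le\pi/4$. By \eqref{def-F}, the leading
growing terms cancel in
\[
e^{i\pi\nu}F^+(x,e^{i\pi}z)+e^{-i\pi\nu}F^-(x,e^{-i\pi}z),
\]
so this solution decays exponentially as $r\to+\infty$. It is nontrivial
for small $z$, by Step~1 and the independence of $F_0^\pm$. Hence $Y$
decays if its Wronskian with this solution is zero. By
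\eqref{finite-order}, that condition has the form
\[
e^{2\pi i\nu}=\nu^N\big(C_0+o(1)\big),\qquad
\nu\to\infty,\quad|\arg\nu|\le\pi/4,
\]
with $N\in\Z$, $C_0\ne0$ and a holomorphic error term. It holds if
$2\pi i(\nu-j)=N\log\nu+\log(C_0+o(1))$ for some $j\in\Z$. For large $j$,
Rouch\'e's theorem gives a root $\nu_j$ of this equation in the unit disc
centred at $j+(N\log j+\log C_0)/(2\pi i)$. The formula for $E_j$ follows
from $m^2-E_j^2=Z(E_j)^2/\nu_j^2$.
\end{proof}

\section{The linearized system}
\label{sect-lin}

We first solve the constraints near $\phi$. Let $\bm\alpha,\beta$ be the
Dirac matrices in the standard representation, and put
$D_0=-i\bm\alpha\cdot\nabla$ and $\bm\Gamma=-i\bm\alpha\beta$. Under
\eqref{ansatz}, the operators $J\partial_r+\kappa\sigma_1/r$, $J$,
$\sigma_3$, $\sigma_1$ correspond to $D_0$, $-i\bm\alpha\cdot x/r$,
$\beta$, $\bm\Gamma\cdot x/r$, respectively. For any $\psi$, the operator
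in \eqref{dirac} therefore corresponds to
\begin{equation}\label{D-3d}
cD_0-\frac i2\bm\alpha\cdot\nabla c+cam\beta
+\kappa c\,\frac{a-1}{r^2}\,x\cdot\bm\Gamma+V .
\end{equation}
From \eqref{constraints} and $c=S(1-2G\mu/r)$ we obtain
\begin{equation}\label{c-prime}
\frac{c'}c=\frac{a^2-1}r-\frac{GaP}r-\frac{G\ech^2a^2q^2}{r^3}.
\end{equation}
Note that $K$, which contains a derivative of $\psi$, has cancelled.

For an integer $s\ge3$, let $\mathcal A^s$ be the space of bounded radial
functions $g$ on $\R^3$ such that $g\in H^s(\{|x|<2\})$ and
$g'\in H^{s-1}((1,\infty),dr)$. It is a Banach algebra. It is contained in
the uniformly local Sobolev space $H^s_{\rm ul}(\R^3)$, and so it acts on
$\cH^s$ by multiplication.

\begin{lemma}\label{lemma-structure}
For each integer $s\ge3$ there is a neighbourhood of $\phi$ in $\cH^s$ on
which \eqref{constraints} can be solved and \eqref{dirac} takes the form
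\begin{equation}\label{quasilinear}
i\partial_t\psi=c[\psi]D_0\psi+\mathcal N(\psi),
\end{equation}
where $\psi\mapsto c[\psi]\in\mathcal A^s$ and
$\psi\mapsto\mathcal N(\psi)\in\cH^s$ are real-analytic.
\end{lemma}

\begin{proof}
Let $\mathcal X^s$ be the space of radial functions
$\varrho\in H^{s-1}(\{|x|<2\})$ such that
$r^2\varrho\in(H^{s-1}\cap L^1)((1,\infty),dr)$. The algebra $\mathcal A^s$
acts on it. The operator
\[
\mathsf T\varrho(x)=\int_0^1t^2\varrho(tx)\,dt
=r^{-3}\int_0^rt^2\varrho(t)\,dt
\]
is bounded on $H^{s-1}(\{|x|<2\})$ by Minkowski's inequality. The vector
field $x\mathsf T\varrho$ has divergence $\varrho$ and no curl, so it
belongs locally to $H^s$. It follows that
$\varrho\mapsto r^2\mathsf T\varrho$ is bounded from $\mathcal X^s$ to
$\mathcal A^s$.

We claim that $|\psi|^2/r^2$, $P/r^2$ and $K/r^2$ are bounded quadratic
maps from $\cH^s$ to $\mathcal X^s$. For $r>1$ this is clear, since there
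the norm of $\cH^s$ is equivalent to that of $H^s(dr)$. Near the centre we
use the radial vector field $\bm j=4\pi\Psi^*\bm\Gamma\Psi\in H^s$, which
equals $x\,\psi^*\sigma_1\psi/r^3$. The claim follows from
\[
\frac{|\psi|^2}{r^2}=4\pi|\Psi|^2,\qquad
\frac P{r^2}=4\pi m\Psi^*\beta\Psi+\kappa\mathsf T(\operatorname{div}\bm j),
\qquad
\frac{K+P}{r^2}=4\pi\Re\Psi^*(D_0+m\beta)\Psi .
\]
Also $q^2/r^4=|x\mathsf T(|\psi|^2/r^2)|^2$ belongs to $\mathcal X^s$, and
locally to $H^s$.

Write $\mu=r^3\mathsf T\varrho$. The second constraint becomes the equation
\[
\varrho=\frac1{r^2}\Big(\frac K{a^2}+\frac Pa\Big)+\frac{\ech^2q^2}{2r^4},
\qquad a^{-2}=1-2Gr^2\mathsf T\varrho,
\]
for $\varrho\in\mathcal X^s$. At the solitary wave, its linearization in
$\varrho$ is the identity plus the product of $r^2\mathsf T$ with a smooth,
exponentially decaying function. The second operator is compact. The kernel
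is trivial, because its elements satisfy $(S\,\delta\mu)'=0$ and
$\delta\mu(0)=0$. By the implicit function theorem,
$\varrho\in\mathcal X^s$ and $a\in\mathcal A^s$ depend analytically on
$\psi$. Integrating the last two constraints, we find that
$S,V,c\in\mathcal A^s$ do so as well.

It remains to consider the two vector coefficients in \eqref{D-3d}. The
fields
\[
\frac{a-1}{r^2}\,x=\frac{2Ga^2}{a+1}\,x\mathsf T\varrho,\qquad
\frac P{r^2}\,x=4\pi m\,(\Psi^*\beta\Psi)\,x+\kappa\bm j
\]
belong to $H^s_{\rm ul}$ and depend analytically on $\psi$. By
\eqref{c-prime}, the same holds for $\nabla c$. Thus all terms of order
zero in \eqref{D-3d} are multipliers of $H^s$.
\end{proof}

Since $\phi$ is real, the first variations $\delta q,\delta\mu,\dots$ at
$\phi$ in a direction $\xi$ depend only on $\Re\xi$. For real $\xi$ put
$\cK\xi=(\delta\cD)\phi$, and extend $\cK$ complex-linearly. Then
\begin{equation}\label{def-L}
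\cL=\begin{bmatrix}\cD-\omega&0\\0&-(\cD-\omega)\end{bmatrix}
+\frac12\begin{bmatrix}\cK&\cK\\-\cK&-\cK\end{bmatrix},
\qquad\operatorname{Dom}\cL=\cH^1\oplus\cH^1 .
\end{equation}

\begin{lemma}\label{lemma-spectrum}
The nonreal spectrum of $\cL$ consists of isolated eigenvalues, and their
imaginary parts are bounded. The eigenfunctions of $\cL$ have components in
$\cH^\infty=\bigcap_s\cH^s$, and the resolvent of $\cL$ preserves
$\cH^\infty\oplus\cH^\infty$.
\end{lemma}

\begin{proof}
Let $\xi$ be real. Varying the second constraint and using the third, we
get $(S\delta\mu)'=c\,\delta K+ca\,\delta P+w'\delta q$. Also
\[
c\,\delta K+ca\,\delta P=2\xi\cdot(\cD-V)\phi+(c\,\phi\cdot J\xi)'
=w\,\delta q'+(c\,\phi\cdot J\xi)' .
\]
Therefore
\begin{equation}\label{first-law}
\delta q=2\int_0^r\phi\cdot\xi\,dr,\qquad
S\delta\mu=w\,\delta q+c\,\phi\cdot J\xi,\qquad
\delta a=\frac{Ga^3}r\,\delta\mu .
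\end{equation}
Fix $0<b<\epsilon$ and put $\gamma=\delta c/c$. Then
\[
\cK\xi=(w\gamma+\delta V)\phi+\tfrac12c\gamma'J\phi+c\,\delta a\,B\phi .
\]
We have $|\phi|\le C\min(r,1)e^{-br}$ and $|B\phi|\le Ce^{-br}$. Thus
\eqref{first-law} and \eqref{c-prime} give
\[
|\delta q|\le C\min(r^{3/2},1)\|\xi\|_0,\qquad
|\delta a|+r|\gamma'|\le Ce^{-br}|\xi(r)|+C\min(r^{1/2},r^{-1})\|\xi\|_0 .
\]
Integrating from infinity, we get $|\gamma|\le C(1+r^{-1/2})\|\xi\|_0$.
Since $\delta S/S=\gamma+2\delta a/a$, the last constraint gives
$|\delta V|\le C\|\xi\|_0$. Altogether,
\begin{equation}\label{K-bound}
|(\cK\xi)(r)|\le Ce^{-br}\big(|\xi(r)|+\|\xi\|_0\big).
\end{equation}

So $\cK$ is bounded on $\cH^0$. It is bounded on $\cH^s$ for integers
$s\ge3$ by Lemma~\ref{lemma-structure}, and hence for all $s\ge0$ by
interpolation. (The spaces $\cH^s$ are the ranges in $H^s$ of one
projection, the average over rotations and parity.) By \eqref{K-bound} and
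Rellich's theorem, $\cK:\cH^1\to\cH^0$ is compact. The operator $\cD$ is
self-adjoint on $\cH^1$, and by \eqref{D-3d} it is uniformly elliptic with
coefficients whose derivatives are all bounded. The lemma follows from the
analytic Fredholm theorem and elliptic regularity.
\end{proof}

We now write the eigenvalue problem as a system of ordinary differential
equations. For a time-dependent solution, put $\chi=\sqrt c\,\psi$, $n=1/c$
and $\mathcal E=\Re\chi^*(i\partial_t-V)\chi$. The Dirac equation becomes
\[
J\chi'=n(i\partial_t-V)\chi+\tfrac i2(\partial_tn)\chi-aB\chi .
\]
It implies $K+aP=n^2\mathcal E$, so the first three constraints can be
written as
\[
q'=n|\chi|^2,\qquad\mu'=\frac{n\mathcal E}S+\frac{\ech^2q^2}{2r^2},\qquad
\frac{S'}S=\frac Gr\big(2n^2\mathcal E-na\,\chi^*B\chi\big).
\]
We substitute $\chi=(f+u)e^{-i\omega t}$, linearize in
$(u_+,u_-)=(u,\bar u)$, and take all perturbations proportional to
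$e^{-i\lambda t}$. With the notation
\begin{gather*}
w_\pm=w\pm\frac\lambda2,\qquad\ell=\frac{\delta S}S,\qquad
\frac{\delta a}a=\frac{Gn}r\,S\delta\mu,\qquad
\frac{\delta n}n=\frac{2\delta a}a-\ell,\\
\delta\mathcal E=f\cdot(w_+u_++w_-u_-)-\delta V\,f\cdot f,
\end{gather*}
the result is
\begin{equation}\label{big}
\begin{aligned}
Ju_\pm'&=H(r,\omega\pm\lambda)u_\pm+(w_\pm\delta n-n\,\delta V)f-\delta a\,Bf,\\
\delta q'&=nf\cdot(u_++u_-)+\delta n\,f\cdot f,\\
S\delta\mu'&=n\,\delta\mathcal E+(\delta n-n\ell)\,w\,f\cdot f+w'\delta q,\\
\ell'&=\frac{Gn}r\Big(2n\,\delta\mathcal E+4w\,\delta n\,f\cdot f
-aBf\cdot(u_++u_-)-\Big(\delta a+\frac{a\,\delta n}n\Big)f\cdot Bf\Big),\\
(\delta V+w\ell)'&=w\ell'-\frac{\ech^2S}{r^2}\,\delta q .
\end{aligned}
\end{equation}
The original unknowns are $\xi_\pm=\sqrt n\,\big(u_\pm+\delta n\,f/(2n)\big)$.

We call a solution of \eqref{big} \emph{regular} if
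$U=(u_+/r,\,u_-/r,\,\delta q/r^2,\,\delta\mu/r^2,\,\ell,\,\delta V)$ is
bounded near $r=0$. Since $f=O(r)$ and $a-1=O(r^2)$, this vector satisfies
\[
U'=-r^{-1}A_1U+A_2(r,\lambda)U,\qquad
A_1=\diag(1+\kappa\sigma_3,\,1+\kappa\sigma_3,\,2,\,2,\,0,\,0)\ge0,
\]
where $A_2$ is bounded near $r=0$ and polynomial in $\lambda$. The regular
solutions are thus the solutions of the Volterra equations
\[
U(r)=U_0+\int_0^r(t/r)^{A_1}A_2(t,\lambda)U(t)\,dt,\qquad U_0\in\ker A_1 .
\]
They form a space of dimension four, and for fixed $U_0$ they are entire in
$\lambda$. They satisfy
\begin{equation}\label{local}
\lambda\,\delta q=f\cdot J(u_+-u_-),\qquad
\lambda S\delta\mu=f\cdot J(w_+u_+-w_-u_-).
\end{equation}
Indeed, the two sides of the first identity vanish at $r=0$, and they have
the same derivative by \eqref{static} and \eqref{big}. The second identity
follows from the first and from \eqref{first-law}, which now reads
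$S\delta\mu=w\,\delta q+\frac12f\cdot J(u_++u_-)$.

Two of the four dimensions come from reparametrizations of time and
time-dependent phase rotations. To remove them, for $\lambda\ne0$ we put
\begin{equation}\label{def-v}
\theta_\pm=\frac\ell2\pm\frac{\delta V+w\ell}\lambda,\qquad
v_\pm=u_\pm-\theta_\pm f,\qquad v=(v_+,v_-)\in\C^4 .
\end{equation}
The \emph{gauge solutions} of \eqref{big} are those for which $\ell$ and
$\delta V+w\ell$ are arbitrary constants, $\delta q=\delta\mu=0$, and
$u_\pm=\theta_\pm f$. They are regular, and they have $v=0$. Let
$\cR(\lambda)$ be the space of all $v$ obtained from regular solutions.

\begin{lemma}\label{lemma-reduction}
Let $\lambda\ne0$.
\begin{enumerate}
\item
The space $\cR(\lambda)$ has dimension two. It has a basis
$v^1(r,\lambda),v^2(r,\lambda)$ of entire functions of $\lambda$.
\item
Every $v\in\cR(\lambda)$ satisfies
\begin{equation}\label{reduced}
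\mathbf Jv'=(\mathbf H+W)v,\qquad\mathbf J=\diag(J,J),\qquad
\mathbf H=\diag\big(H(r,\omega+\lambda),H(r,\omega-\lambda)\big),
\end{equation}
where $W$ is the symmetric matrix
\begin{equation}\label{def-W}
W=\frac{Gn}r\big(\mathbf g\mathbf p^T+\mathbf p\mathbf g^T\big)
+\Big(\frac{Gn}r\Big)^2\varpi\,\mathbf p\mathbf p^T
-\frac{\ech^2S}{r^2}\,\mathbf d\mathbf d^T ,
\end{equation}
with $\varpi=f\cdot(8nw-3aB)f$ and
\[
\mathbf g_\pm=(2nw_\pm-aB)f,\qquad
\mathbf p_\pm=\mp\frac{w_\pm}\lambda Jf,\qquad
\mathbf d_\pm=\mp\frac1\lambda Jf .
\]
\item
If $\lambda$ is real and $v\in\cR(\lambda)$, then $v^*\mathbf Jv=0$.
\item
If a nonzero $v\in\cR(\lambda)$ decays exponentially, then $\lambda$ is an
eigenvalue of $\cL$ with an exponentially decaying eigenfunction.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take the regular solutions given by two independent vectors $U_0$ with
$\ell(0)=\delta V(0)=0$. Together with the gauge solutions, they span all
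regular solutions. For them $\theta_\pm(0)=0$, so $v_\pm/r$ and $u_\pm/r$
have the same limits at $r=0$, and the two resulting functions $v$ are
independent. After multiplication by $\lambda$ they are entire.

(2) Since $f\cdot Jf=0$, the identities \eqref{local} say that
$\delta q=\mathbf d\cdot v$ and $S\delta\mu=\mathbf p\cdot v$. We insert
$u_\pm=v_\pm+\theta_\pm f$ in \eqref{big} and use
\[
\pm\lambda\theta_\pm=w_\pm\ell+\delta V,\qquad\theta_++\theta_-=\ell,\qquad
w_+\theta_++w_-\theta_-=2w\ell+\delta V .
\]
All undifferentiated terms in $\ell$ and $\delta V$ cancel, and we are left
with
\begin{gather*}
Jv_\pm'=H(r,\omega\pm\lambda)v_\pm+\frac{\delta a}a\,\mathbf g_\pm
-\theta_\pm'Jf,\qquad
-\theta_\pm'Jf=\ell'\,\mathbf p_\pm-\frac{\ech^2S}{r^2}\,\delta q\,\mathbf d_\pm,\\
\ell'=\frac{Gn}r\Big(\mathbf g\cdot v+\varpi\,\frac{\delta a}a\Big),\qquad
\frac{\delta a}a=\frac{Gn}r\,\mathbf p\cdot v .
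\end{gather*}
These equations combine to give \eqref{reduced}.

(3) For real $\lambda$ the matrix $\mathbf H+W$ is real and symmetric, so
$v^*\mathbf Jv$ is constant. It vanishes at $r=0$.

(4) By the formulae in (2), the functions $\delta q$, $\delta\mu$, $\ell'$
and $(\delta V+w\ell)'$ decay exponentially. After subtracting a gauge
solution, we have $\ell(\infty)=\delta V(\infty)=0$. All boundary
conditions for the linearized constraints now hold, so
$\delta q,\delta\mu,\ell,\delta V$ are the variations determined by
$(\xi_++\xi_-)/2$. The functions $\xi_\pm$ decay exponentially and solve
the eigenvalue equation for $r>0$. The corresponding spinors \eqref{ansatz}
are bounded near the origin, so the equation holds on $\R^3$ in the sense
of distributions, and $\xi_\pm\in\cH^1$. If both $\xi_\pm$ were zero, then
all the variations would be zero, and so would $v$.
\end{proof}

Define $\mathbf H_\ext$ in the same way as $\mathbf H$, with $H_\ext$ in
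place of $H$. By Lemma~\ref{lemma-tail}, for every $b<\epsilon$,
\begin{equation}\label{remainder}
\mathbf H+W-\mathbf H_\ext=O(e^{-2b\Re r})\qquad\text{in }\Sigma_{R,\theta},
\end{equation}
locally uniformly in $\lambda\ne0$. Note also that $\lambda^2W$ is a
polynomial in $\lambda$.

\section{Proof of linear instability}
\label{sect-proof}

At $\lambda=\lambda_0$, the limit of $-\mathbf J\mathbf H$ as $r\to\infty$
has purely imaginary spectrum. Hence, for $\lambda$ near $\lambda_0$ and
for $r,t\ge R$ with $R$ large, the propagators of \eqref{reduced} and of
$\mathbf Jv'=\mathbf H_\ext v$ are bounded by $Ce^{\epsilon|r-t|/10}$. Let
$\Phi(r,\lambda)$ be the fundamental matrix of the second system, with
$\Phi(R,\lambda)=1$. By \eqref{remainder}, $\Phi^{-1}v$ converges as
$r\to\infty$ for every solution $v$ of \eqref{reduced}. It follows that
there is a unique solution $v^\ext=(v_+^\ext,v_-^\ext)$ of
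$\mathbf Jv'=\mathbf H_\ext v$ such that
\begin{equation}\label{equivalence}
v-v^\ext=O(e^{-\epsilon r}).
\end{equation}
The linear map $v\mapsto v^\ext$ is holomorphic in $\lambda$. It is
bijective, since no nontrivial solution of either system is
$O(e^{-\epsilon r})$. The components $v_\pm^\ext$ solve \eqref{exterior}
with $E=\omega\pm\lambda$. We think of $v_+^\ext$ as the radiation field of
$v$.

The next proposition takes the place of the Fermi golden rule.

\begin{proposition}\label{prop-radiation}
For all $\lambda$ in a punctured neighbourhood of $\lambda_0$, every
nonzero $v\in\cR(\lambda)$ has $v_+^\ext\ne0$.
\end{proposition}

The proof needs two lemmas. The first one continues the condition
$v_+^\ext=0$ to all of $(0,\lambda_0]$. This cannot be done by integrating
along the real $r$-axis, because the growth rate $k(\omega-\lambda)$ may be
much larger than the decay rate $2\epsilon$ of the coupling. We use complex
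rays instead.

\begin{lemma}\label{lemma-riccati}
Let $I=[\lambda_1,\lambda_0]$ with $\lambda_1>0$. There are
$b\in(3\epsilon/4,\epsilon)$, $R_1>0$ and a $2\times2$ matrix function
$X(r,\lambda)=O(e^{-2br})$, defined for $r>R_1$ and holomorphic in
$\lambda$ near $I$, with the following properties. The subspaces
$\{v_+=X(r,\lambda)v_-\}$ are invariant under \eqref{reduced}, and
\begin{equation}\label{b-large}
k(\omega+\lambda)+k(\omega-\lambda)<2b
\qquad\text{for }\lambda\in I\text{ with }\lambda\le m-\omega .
\end{equation}
\end{lemma}

\begin{proof}
Write \eqref{reduced} as $v'=Av$, with $2\times2$ blocks $A_{\pm\pm}$.
Invariance is equivalent to the Riccati equation
\begin{equation}\label{riccati}
X'=A_{+-}+A_{++}X-XA_{--}-XA_{-+}X .
\end{equation}
The diagonal blocks are $A_\pm^\infty+O(1/|r|)$, where
$A_\pm^\infty=-J(\omega\pm\lambda-m\sigma_3)$. Put
$k_\pm=k(\omega\pm\lambda)$. The linear map
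$\mathcal S_\lambda X=A_+^\infty X-XA_-^\infty$ has the four eigenvalues
$\pm k_+\pm k_-$.

For $\lambda\in I$, none of them lies in $(-\infty,-2\epsilon]$. Indeed,
$k_-$ is real. If $\lambda>m-\omega$, then $k_+$ is imaginary and nonzero,
so the eigenvalues are not real. If $0<\lambda\le m-\omega$, then
$k_\pm\ge0$, and $k_++k_-<2\epsilon$ because $k$ is strictly concave on
$[-m,m]$. By compactness we can choose $b\in(3\epsilon/4,\epsilon)$ and
$\theta\in(0,\pi/2)$ such that, for all $\lambda$ in a complex
neighbourhood of $I$, the spectrum of $\mathcal S_\lambda+2b$ lies in a
fixed compact subset of
\[
\mathcal O=\{\zeta\ne0:|\arg\zeta|<\pi/2+\theta\}.
\]
This implies \eqref{b-large}.

Let $\mathcal B$ be the space of bounded holomorphic matrix functions on
$\Sigma_{R_1,\theta}$. For $\zeta\in\mathcal O$, choose $|\tau|\le\theta$
with $\Re(e^{i\tau}\zeta)>0$, and set
\[
(\mathcal G(\zeta)F)(r)=-\int_0^{\infty e^{i\tau}}e^{-\zeta t}F(r+t)\,dt,
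\qquad F\in\mathcal B .
\]
By Cauchy's theorem this does not depend on $\tau$. So $\mathcal G(\zeta)$
is a bounded operator on $\mathcal B$, holomorphic in $\zeta\in\mathcal O$,
and it is a right inverse of $\partial_r-\zeta$. Integrating over a contour
in $\mathcal O$ around the compact set above, we obtain
\[
\mathcal G_\lambda=\frac1{2\pi i}\oint(\zeta-\mathcal S_\lambda-2b)^{-1}
\mathcal G(\zeta)\,d\zeta .
\]
This is a right inverse of $\partial_r-\mathcal S_\lambda-2b$. It is
holomorphic in $\lambda$, and its norm is bounded independently of $R_1$.

The matrix $X=e^{-2br}\Xi$ solves \eqref{riccati} if
\[
\Xi=\mathcal G_\lambda\Big(e^{2br}A_{+-}+(A_{++}-A_+^\infty)\Xi
-\Xi(A_{--}-A_-^\infty)-e^{-2br}\,\Xi A_{-+}\Xi\Big).
\]
Apply \eqref{remainder} with an exponent between $b$ and $\epsilon$. All
four coefficients on the right then tend to zero in $\mathcal B$ as
$R_1\to\infty$, uniformly for $\lambda$ near $I$. For large $R_1$, the
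right-hand side is a contraction of the unit ball of $\mathcal B$, and its
fixed point is holomorphic in $\lambda$.
\end{proof}

The second lemma identifies the singularity at zero frequency. For small
$\lambda$, we write $\yg_\pm=\yg(r,\omega\pm\lambda)$ and
$\yd_\pm=\yd(r,\omega\pm\lambda)$.

\begin{lemma}\label{lemma-log}
For small real $\lambda>0$ the integral
\[
\mathcal I(\lambda)=\int_R^\infty\yg_+\cdot W_{+-}\,\yg_-\,dr
\]
converges. There is a constant $C_1$ such that, as $\lambda\to0+$,
\begin{equation}\label{log}
\mathcal I(\lambda)=\frac{C_1}{\lambda^2}
+\frac{2C_f^2}\epsilon\,(Gm^2-\ech^2)\log\frac1\lambda+O(1).
\end{equation}
\end{lemma}

\begin{proof}
Put $\rho_\pm=f\cdot J\yg_\pm$ and $h_\pm=\mathbf g_\pm\cdot\yg_\pm$. By
\eqref{def-W}, the integrand is $T_1+T_2$, where
\[
T_1=\frac{Gn}{\lambda r}\big(w_+\rho_+h_--w_-\rho_-h_+\big),\qquad
T_2=\frac{\rho_+\rho_-}{\lambda^2r^2}\big(\ech^2S-G^2n^2\varpi\,w_+w_-\big).
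\]
By \eqref{yd-yg} and \eqref{f-asym}, both terms contain the factor
$\mathcal W=C_f^2e^{-\delta_\lambda r}r^{\tau_\lambda}$, where
\begin{align*}
\delta_\lambda&=2k(\omega)-k(\omega+\lambda)-k(\omega-\lambda)
=\frac{m^2}{\epsilon^3}\lambda^2+O(\lambda^4),\\
\tau_\lambda&=2\nu(\omega)-\nu(\omega+\lambda)-\nu(\omega-\lambda)
=O(\lambda^2).
\end{align*}

We start with $T_1$. Let $\vartheta_0,\vartheta_\pm$ be the values of
$\vartheta$ at $E=\omega,\,\omega\pm\lambda$. At $r=\infty$ we have $a=n=1$
and
\[
2w_\pm=m\cos2\vartheta_0+m\cos2\vartheta_\pm
=2m\cos(\vartheta_\pm+\vartheta_0)\cos(\vartheta_\pm-\vartheta_0).
\]
After removal of $C_f$, the exponentials and the powers of $r$, the
quantities $\rho_\pm$, $f\cdot\yg_\pm$, $f\cdot\sigma_3\yg_\pm$ tend to
$-\sin(\vartheta_\pm+\vartheta_0)$, $\cos(\vartheta_\pm+\vartheta_0)$,
$\cos(\vartheta_\pm-\vartheta_0)$. The corresponding limits of
$w_\pm\rho_\pm$ and $h_\pm$ are
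\[
-\frac m2\cos(\vartheta_\pm-\vartheta_0)\sin(2\vartheta_\pm+2\vartheta_0)
\qquad\text{and}\qquad
m\cos(\vartheta_\pm-\vartheta_0)\cos(2\vartheta_\pm+2\vartheta_0).
\]
Hence, uniformly for $\lambda$ in a small complex disc,
\[
\frac{w_+\rho_+h_--w_-\rho_-h_+}{\mathcal W}
=-\frac{m^2}2\cos(\vartheta_+-\vartheta_0)\cos(\vartheta_--\vartheta_0)
\sin(2\vartheta_+-2\vartheta_-)+O(1/r).
\]
Since $d(2\vartheta)/dE=-1/k$, the main term is
$m^2\lambda/\epsilon+O(\lambda^3)$. The error is holomorphic and odd in
$\lambda$, so it is $O(\lambda/r)$ by the Schwarz lemma. Thus
\begin{equation}\label{T1}
T_1=\mathcal W\Big(\frac{Gm^2}{\epsilon r}+O(\lambda^2r^{-1})+O(r^{-2})\Big).
\end{equation}

Next, $\lambda^2r^2T_2/\mathcal W$ is holomorphic and even in $\lambda$,
and it is bounded uniformly in $r$. By \eqref{f-asym} and
$\yd\cdot J\yg=-k/m$, its value at $\lambda=0$ is
$\ech^2\epsilon^2/m^2+b_0(r)$, where $b_0$ decays exponentially. Thus
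\begin{equation}\label{T2}
T_2=\frac{\mathcal W}{\lambda^2r^2}
\Big(\frac{\ech^2\epsilon^2}{m^2}+b_0(r)+O(\lambda^2)\Big).
\end{equation}

For real $\lambda\to0$ we have $\delta_\lambda>0$ and
$\tau_\lambda=O(\delta_\lambda)$. Therefore
\begin{align*}
\int_R^\infty e^{-\delta_\lambda r}r^{\tau_\lambda-1}\,dr
&=\log\frac1{\delta_\lambda}+O(1),\\
\int_R^\infty e^{-\delta_\lambda r}r^{\tau_\lambda-2}\,dr
&=\frac1R-\delta_\lambda\log\frac1{\delta_\lambda}+O(\lambda^2),
\end{align*}
where the second formula follows from the first by integration by parts.
The term $b_0$ contributes a constant multiple of $\lambda^{-2}$, up to
$O(1)$. By \eqref{T1} and \eqref{T2}, the coefficient of
$\log(1/\delta_\lambda)$ in $\mathcal I(\lambda)$ is
\[
C_f^2\Big(\frac{Gm^2}\epsilon
-\frac{\ech^2\epsilon^2}{m^2}\cdot\frac{m^2}{\epsilon^3}\Big)
=\frac{C_f^2}\epsilon\,(Gm^2-\ech^2).
\]
This proves \eqref{log}.
\end{proof}

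\begin{proof}[Proof of Proposition~\ref{prop-radiation}]
The determinant of the map $\cR(\lambda)\ni v\mapsto v_+^\ext(R)\in\C^2$,
in the basis $v^1,v^2$, is holomorphic near $\lambda_0$. We assume that it
vanishes identically and derive a contradiction.

\smallskip
\emph{Step 1: continuation to small $\lambda$.}
Take $X$ from Lemma~\ref{lemma-riccati}. Let $\lambda$ be near $\lambda_0$.
A solution of \eqref{reduced} with $v_+=Xv_-$ has $v_+=O(e^{-\epsilon r})$,
and hence $v_+^\ext=0$. Each of the conditions $v_+=Xv_-$ and $v_+^\ext=0$
defines a space of solutions of dimension two, so the conditions are
equivalent. Consequently, the function
\[
\det\big(v_+^1-Xv_-^1,\ v_+^2-Xv_-^2\big)\big|_{r=R_1+1}
\]
vanishes near $\lambda_0$. By analyticity it vanishes on $I$.

So for each $\lambda\in I$ there is a nonzero $\tilde v\in\cR(\lambda)$
with $\tilde v_+=X\tilde v_-$. Its second component satisfies
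$\tilde v_-'=(A_-^\infty+o(1))\tilde v_-$. Therefore
$\tilde v_+=O(e^{(k_--2b+\eta)r})$ for every $\eta>0$. Now $\lambda_1>0$
was arbitrary. Using \eqref{b-large}, we conclude that for every small real
$\lambda>0$ there is a nonzero $\tilde v\in\cR(\lambda)$ with
\begin{equation}\label{no-rad}
\tilde v_+\to0\quad\text{and}\quad\yg_+\cdot J\tilde v_+\to0
\qquad\text{as }r\to\infty .
\end{equation}

\smallskip
\emph{Step 2: the amplitudes of the growing waves.}
Put $\eta=\epsilon/10$, and choose a small $\lambda_*>0$ such that
$|k(\omega\pm\lambda)-\epsilon|<\eta$ for $|\lambda|\le\lambda_*$. The
estimates below hold for $0<|\lambda|\le\lambda_*$, and they are uniform on
the circle $|\lambda|=\lambda_*$. The functions $\yg_\pm$ and all solutions
$v$ of \eqref{reduced} are $O(e^{(\epsilon+\eta)r})$, while
$\yd_\pm=O(e^{-(\epsilon-\eta)r})$. Expand $v_\pm$ in the basis
$\yg_\pm,\yd_\pm$. By \eqref{remainder} with $b=\epsilon-\eta$, the
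coefficient of $\yg_\pm$ has derivative $O(e^{-(2\epsilon-4\eta)r})$, and
the coefficient of $\yd_\pm$ has derivative $O(e^{4\eta r})$. So the first
coefficient has a limit $\mathfrak a_\pm(v)$, and
\begin{equation}\label{amplitudes}
v_\pm=\mathfrak a_\pm(v)\,\yg_\pm+O(e^{-(\epsilon-5\eta)r}).
\end{equation}

For $v=v^1$ or $v=v^2$ and fixed $r$, the coefficients are holomorphic in
the whole disc $|\lambda|\le\lambda_*$, by Lemma~\ref{lemma-reduction}(1).
By the maximum principle, uniform convergence on the circle implies uniform
convergence in the disc. Hence $\mathfrak a_\pm(v^1)$ and
$\mathfrak a_\pm(v^2)$ are holomorphic in the disc, including at
$\lambda=0$. Put
\[
v=\mathfrak a_+(v^1)\,v^2-\mathfrak a_+(v^2)\,v^1,\qquad
\mathsf E(\lambda)=\mathfrak a_-(v).
\]
Then $\mathfrak a_+(v)=0$, and $\mathsf E$ is the determinant of the map
$(\mathfrak a_+,\mathfrak a_-):\cR(\lambda)\to\C^2$. By \eqref{amplitudes}
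and Lemma~\ref{lemma-reduction}(4), every zero $\lambda\ne0$ of $\mathsf E$
is an eigenvalue of $\cL$. The nonreal eigenvalues are isolated, so
$\mathsf E\not\equiv0$.

\smallskip
\emph{Step 3: the contradiction.}
For this solution $v$, equations \eqref{reduced}, \eqref{remainder} and
\eqref{amplitudes} give
\begin{align*}
(\yg_+\cdot Jv_+)'
&=\yg_+\cdot\big((\mathbf H+W-\mathbf H_\ext)v\big)_+\\
&=\mathsf E(\lambda)\,\yg_+\cdot W_{+-}\,\yg_-+O(e^{-(2\epsilon-8\eta)r}).
\end{align*}
Therefore the function
\[
\Omega(r,\lambda)=\lambda^2\Big(\yg_+\cdot Jv_+
-\mathsf E(\lambda)\int_R^r\yg_+\cdot W_{+-}\,\yg_-\,dr\Big)
\]
converges as $r\to\infty$, uniformly on $|\lambda|=\lambda_*$. For fixed
$r$ it is holomorphic in the disc, because $\lambda^2W$ is a polynomial in
$\lambda$. So it converges in the disc to a holomorphic function
$\Omega_\infty(\lambda)$.

Let $\lambda>0$ be small, so that $\mathsf E(\lambda)\ne0$. The solution
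$\tilde v$ in \eqref{no-rad} has $\mathfrak a_+(\tilde v)=0$, and is
therefore a nonzero multiple of $v$. Thus $\yg_+\cdot Jv_+\to0$, and
\[
\mathcal I(\lambda)=-\frac{\Omega_\infty(\lambda)}{\lambda^2\,\mathsf E(\lambda)} .
\]
The right-hand side is meromorphic at $\lambda=0$. This is incompatible
with \eqref{log}, since $C_f\ne0$ and $Gm^2\ne\ech^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}(1)]
For $\lambda$ near $\lambda_0$, consider the linear functional
$v\mapsto y^{\rm out}(\cdot,\omega+\lambda)\cdot Jv_+^\ext$ on
$\cR(\lambda)$. Its values $l_1,l_2$ on $v^1,v^2$ are holomorphic in
$\lambda$. Let $v(\cdot,\lambda)$ be $l_1v^2-l_2v^1$, divided by the
highest power of $\lambda-\lambda_0$ which divides both $l_1$ and $l_2$. If
$l_1\equiv l_2\equiv0$, let $v=v^1$. In either case we obtain a holomorphic
family $v(\cdot,\lambda)\in\cR(\lambda)\setminus\{0\}$ near $\lambda_0$
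such that
\[
v_+^\ext=C_{\rm out}(\lambda)\,y^{\rm out}(\cdot,\omega+\lambda).
\]
By Proposition~\ref{prop-radiation}, $C_{\rm out}(\lambda)\ne0$ for
$\lambda\ne\lambda_0$. Put
\[
y=v_-^\ext,\qquad\mathcal F(\lambda)=\Im(y^*Jy)\big|_{r=R}.
\]
The function $\mathcal F$ is smooth in $(\Re\lambda,\Im\lambda)$. For real
$\lambda$, Lemma~\ref{lemma-reduction}(3) and \eqref{equivalence} show that
the constant $(v^\ext)^*\mathbf Jv^\ext$ is zero. By \eqref{out-flux},
$\mathcal F(\lambda)$ is then a positive multiple of
$|C_{\rm out}(\lambda)|^2$. This has two consequences. First,
\begin{equation}\label{flux-positive}
\mathcal F(\lambda)>0\qquad\text{for real }\lambda\ne\lambda_0
\text{ near }\lambda_0 .
\end{equation}
Second, $y\not\equiv0$ at $\lambda=\lambda_0$, since otherwise
$C_{\rm out}(\lambda_0)=0$ and $v(\cdot,\lambda_0)=0$.

We can therefore apply Lemma~\ref{lemma-threshold} to $y$, with
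$E=\omega-\lambda$. It gives points $\lambda_j=\omega-E_j$ at which $y$
decays exponentially. They have the asymptotics stated in \eqref{rydberg},
and in particular $\Re\lambda_j<\lambda_0$. It remains to find the sign of
$\Im\lambda_j$. By \eqref{exterior},
$(y^*Jy)'=-2i\,(\Im\lambda)\,a_\ext^2|y|^2$. Integrating, we get
\[
2\,\Im\lambda_j\int_R^\infty a_\ext^2\,|y(r,\lambda_j)|^2\,dr
=\mathcal F(\lambda_j)\ge\mathcal F(\Re\lambda_j)-C|\Im\lambda_j| .
\]
The integral tends to infinity with $j$, by Fatou's lemma and the first
assertion of Lemma~\ref{lemma-threshold}. If $\Im\lambda_j\le0$ for a large
$j$, it follows that $\mathcal F(\Re\lambda_j)\le0$, contrary to
\eqref{flux-positive}. So $\Im\lambda_j>0$ for all large $j$.

Now $y^{\rm out}(\cdot,\omega+\lambda_j)$ also decays exponentially, and by
\eqref{equivalence} so does $v(\cdot,\lambda_j)$. By
Lemma~\ref{lemma-reduction}(4), $\lambda_j$ is an eigenvalue of $\cL$. The
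eigenfunction is smooth by Lemma~\ref{lemma-spectrum}.
\end{proof}

\section{Proof of nonlinear instability}
\label{sect-nonlin}

We prove Theorem~\ref{thm-main}(2) by means of approximate solutions of
high order, as in \cite{Gre00}. Fix an integer $s\ge4$. For real
$g\in\mathcal A^l$ and $l\ge3$, integration by parts and the usual
commutator estimate in uniformly local spaces \cite{Kat75a} give
\begin{equation}\label{energy}
\big|\Im\langle gD_0\zeta,\zeta\rangle_{\cH^l}\big|
\le C\|g\|_{\mathcal A^l}\|\zeta\|_l^2 .
\end{equation}
By Lemma~\ref{lemma-structure} and \eqref{energy}, the standard iteration
for quasilinear symmetric hyperbolic equations \cite{Kat75a,Kat75b} applies
to \eqref{quasilinear}: the iterates are bounded in $\cH^s$ and converge in
$\cH^{s-1}$. Thus the Cauchy problem is locally well posed near $\phi$ in
$\cH^s$. A solution $\psi=(\phi+\zeta)e^{-i\omega t}$ continues as long as
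$\|\zeta\|_s\le2r_0$, where $r_0>0$ is small and fixed.

Write the equation as $\partial_t\zeta=\mathfrak F(\zeta)$, and regard the
spaces $\cH^l$ as real. For every $l\ge3$, the map
$\mathfrak F:\cH^{l+1}\to\cH^l$ is smooth near $0$, and $\mathfrak F(0)=0$.
The complexification of $\mathfrak A=\mathfrak F'(0)$ is $-i\cL$. By
Theorem~\ref{thm-main}(1) and Lemma~\ref{lemma-spectrum}, the number
\[
\gamma_*=\sup\{\Re\Lambda:\Lambda\in\operatorname{spec}\mathfrak A\}
\]
is positive and finite, and there is an eigenvalue $\Lambda$ of
$\mathfrak A$ with $\gamma=\Re\Lambda>\gamma_*/2$. Choose an eigenvector
$\Xi_{10}$ in the complexification such that
$\Xi=\Xi_{10}+\overline{\Xi_{10}}\ne0$, and put
$\Xi_{01}=\overline{\Xi_{10}}$. The operator $\mathfrak A$ is injective on
the span of $\Xi_{10}$ and $\Xi_{01}$, while $\mathfrak A(i\phi)=0$. Hence
\begin{equation}\label{transversal}
\Xi\notin\R\,i\phi .
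\end{equation}

For an integer $N\ge1$, we look for an approximate solution
\[
\zeta_N(t)=\sum_{\substack{j,l\ge0\\1\le j+l\le N}}
e^{(j\Lambda+l\bar\Lambda)t}\,\Xi_{jl}.
\]
Taylor expansion of $\mathfrak F$ leads, for $j+l\ge2$, to equations
$(j\Lambda+l\bar\Lambda-\mathfrak A)\Xi_{jl}=F_{jl}$, where $F_{jl}$ is a
sum of multilinear expressions in the coefficients of lower order. Since
$(j+l)\gamma>\gamma_*$, Lemma~\ref{lemma-spectrum} allows us to solve them
successively, with smooth $\Xi_{jl}$ in all the Sobolev spaces. By
uniqueness $\Xi_{lj}=\overline{\Xi_{jl}}$, so $\zeta_N(t)\in\cH^\infty$.
There is $t_N<0$ such that, for $t\le t_N$,
\begin{equation}\label{residual}
\|\zeta_N\|_{s+1}\le r_0,\qquad
\|\partial_t\zeta_N-\mathfrak F(\zeta_N)\|_s\le C_Ne^{(N+1)\gamma t}.
\end{equation}
The operator in \eqref{dirac} is symmetric for every $\psi$. Therefore
\eqref{residual} also gives
$\|\phi+\zeta_N(t)\|_0^2=Q+O(e^{(N+1)\gamma t})$.

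For $t_0<t_N$, let $\zeta$ be the exact solution for which
$\phi+\zeta(t_0)$ is the positive multiple of $\phi+\zeta_N(t_0)$ with
particle number $Q$. The difference $d=\zeta-\zeta_N$ satisfies
$\|d(t_0)\|_s\le C_Ne^{(N+1)\gamma t_0}$, after increasing $C_N$, and
\begin{align*}
i\partial_td={}&\big(c[\phi+\zeta]D_0-\omega\big)d
+\big(c[\phi+\zeta]-c[\phi+\zeta_N]\big)D_0(\phi+\zeta_N)\\
&+\mathcal N(\phi+\zeta)-\mathcal N(\phi+\zeta_N)
-i\big(\partial_t\zeta_N-\mathfrak F(\zeta_N)\big).
\end{align*}
As long as $t\le t_N$ and $\|d\|_s\le r_0$, Lemma~\ref{lemma-structure},
\eqref{energy} and \eqref{residual} give
\[
\frac{\mathrm d}{\mathrm dt}\|d\|_s\le C_*\|d\|_s+C_Ne^{(N+1)\gamma t},
\]
where $C_*$ does not depend on $N$. Fix $N$ with $(N+1)\gamma>C_*$. By
Gronwall's inequality and a continuity argument, there are $t_N'\le t_N$
and $C_N'$, independent of $t_0$, such that for $t_0<t_N'$ the solution
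exists on $[t_0,t_N']$ and satisfies
\[
\|d(t)\|_s\le C_N'e^{(N+1)\gamma t}\le r_0/2 .
\]

At any time $t\in[t_0,t_N']$ with $e^{\Lambda t}>0$, we therefore have
$\zeta(t)=e^{\gamma t}\,\Xi+O(e^{2\gamma t})$, uniformly in $t_0$. By
\eqref{transversal}, $\Xi$ is transversal to the circle
$\{e^{i\theta}\phi\}$. So we can fix a sufficiently negative time $t_*$
with $e^{\Lambda t_*}>0$, and a number $d_0>0$, such that
\[
\inf_{\theta\in\R}\|\phi+\zeta(t_*)-e^{i\theta}\phi\|_0\ge d_0
\qquad\text{for all }t_0<t_* .
\]
On the other hand, $\|\zeta(t_0)\|_s\to0$ as $t_0\to-\infty$. For $t_0$
sufficiently negative, the solution
$\psi(t)=(\phi+\zeta(t_0+t))e^{-i\omega t}$ and the time $T=t_*-t_0$ have
all the required properties. This completes the proof of
Theorem~\ref{thm-main}.\qed

\end{document}
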